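\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\AW}{$AW^*$}
\newcommand{\sa}{{\rm sa}}
\newcommand{\Proj}{{\rm Proj}}
\newcommand{\mcp}{{\sf Mcp}}
\newcommand{\eps}{\varepsilon}

\title{Properly infinite \AW-algebras are monotone complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an \AW-algebra every family of projections has a join. It is an old question whether every bounded directed family of self-adjoint elements must then have a supremum. Christensen and Pedersen proved in 1984 that, in a properly infinite algebra, this holds for sequences. We prove it for arbitrary directed families, with no assumption on states, on the centre or on cardinalities. This answers the question in types ${\rm II}_\infty$ and ${\rm III}$ and leaves only type ${\rm II}_1$.

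\medskip

The strategy has analogies with Gigli's theory of hyperbolic Banach spaces. We add a time direction, in the form of an isometry, and lift increasing families to the complete lattice of projections that are closed towards the future.

We also show that completely additive positive maps on a properly infinite \AW-algebra preserve directed suprema. In particular, properly infinite \AW-subalgebras are monotone closed, which answers a question of Hamana for such subalgebras.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}

Much of the theory of operator algebras rests on taking limits of increasing families. There are two classical ways of asking for such limits without referring to a Hilbert space. Kaplansky's \AW-algebras \cite{Kap51} ask for them at the level of projections. Monotone complete $C^*$-algebras \cite{KP70,SW15} ask that every bounded directed set of self-adjoint elements has a least upper bound.

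The second condition implies the first. In fact a $C^*$-algebra is an \AW-algebra exactly when its maximal abelian $*$-subalgebras are monotone complete \cite{SW15b}. The converse question,
\[
\text{Is every \AW-algebra monotone complete?}
\]
has been open for decades, see \cite{CP84,SW15,SW15b}. Every \AW-algebra is the direct sum of a finite type I part, a type ${\rm II}_1$ part and a properly infinite part. The answer is classically positive in type I. For the properly infinite part, the following was known.
\begin{itemize}
\item[i)] Christensen and Pedersen \cite{CP84} showed that bounded increasing \emph{sequences} have suprema. This gives monotone completeness if the algebra has a faithful state, see \cite{SW15}.
\item[ii)] Sait\^o and Wright \cite{SW91} gave a transfinite form of their argument. It has recently been revisited by Arulseelan \cite{Aru26}, who also obtains criteria for suprema to be preserved by embeddings. These results depend on a sufficiently large supply of orthogonal projections.
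\end{itemize}
These arguments dilate an increasing family to an increasing family of projections, and use up a new projection at each step. They stop when the supply ends. To our knowledge, the problem was open even for type III factors in which all orthogonal families are countable.

Our way around this obstacle has analogies with Gigli's work \cite{Gig25}. There the basic notion of completeness is directed completeness, and the basic maps are those with the Monotone Convergence Property, or $\mcp$, meaning that they preserve directed suprema. Missing suprema are found in a complete lattice of lower sets. Norm bounds are turned into causal relations by adding a time coordinate. The analogies are summarized in the following dictionary:
\[
\begin{array}{c|c}
\text{In \cite{Gig25}}&\text{Here}\\
\hline
\text{adding a coordinate of opposite sign}&\text{passing from $y$ to the form $y\oplus(-1)$}\\
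\text{the complete lattice of closed lower sets}&\text{the projections invariant under an isometry $S$}\\
\text{maps with the $\mcp$}&\text{the compressions $p\mapsto x^*px$}
\end{array}
\]
The second line is the decisive one. We think of $S$ as one step in time. A projection that is closed towards the future contains its own time translates, and these provide the room for the next dilation. Since this property survives arbitrary meets, the room never runs out. What we take from \cite{Gig25} is some of its language; none of its theorems is needed in the proofs.

\subsection{Main results}

Our {\bf first main result} is that
\[
\text{every properly infinite \AW-algebra is monotone complete,}
\]
see Theorem \ref{thm:main}. It follows from a lifting statement, Theorem \ref{thm:lift}: after normalization, every bounded well-ordered chain of self-adjoint elements, of any length, is the compression of a chain of projections \emph{of the same algebra}. Consequently every \AW-algebra without a type ${\rm II}_1$ summand is monotone complete (Corollary \ref{cor:types}).

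Our {\bf second main result} is that, on a properly infinite \AW-algebra,
\[
\text{every completely additive positive map has the $\mcp$,}
\]
see Theorem \ref{thm:add}. For functionals on von Neumann algebras this is a classical theorem of Dixmier. Hamana asked whether an \AW-subalgebra of a type I \AW-algebra is monotone closed, see \cite[Remark 6.8]{Aru26}. Corollary \ref{cor:closed} gives a positive answer for all properly infinite subalgebras, whatever the type of the ambient algebra.

Both results use the fact that the join of a directed family of projections is also its supremum among self-adjoint elements. This property, called \emph{normality}, was introduced by Wright \cite{Wri80} and proved for factors in \cite{SW91}. We recall that the general case was announced in 2026 by Arulseelan and Hanson, and we claim no priority for it. To keep the paper self-contained we give a short direct proof in Section \ref{se:null}.

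\subsection{Some directions for further research}

Two natural problems remain.
\begin{itemize}
\item[i)] We do \emph{not} settle the type ${\rm II}_1$ case. The lifting statement is false in finite algebras (Remark \ref{re:finite}). By Corollary \ref{cor:types}, what remains is to decide whether every \AW-algebra of type ${\rm II}_1$ is a corner of a properly infinite one.
\item[ii)] For the same reason, we do not answer Hamana's question for subalgebras of type ${\rm II}_1$.
\end{itemize}

\section{Directed suprema of projections}

\subsection{Definitions and the reduction to chains}

An {\bf \AW-algebra} is a unital $C^*$-algebra $M$ in which the left annihilator of every subset has the form $Mp$ for a projection $p$. We use the following standard facts \cite{Kap51,Ber72}. Every $x\in M$ has a left support, namely a projection $\ell(x)$ such that, for $y\in M$,
\begin{equation}\label{eq:supp}
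yx=0\qquad\Leftrightarrow\qquad y\,\ell(x)=0.
\end{equation}
The set $\Proj(M)$ of projections is a complete lattice, and
\begin{equation}\label{eq:join}
yp_i=0\quad\forall i\qquad\Rightarrow\qquad y\Big(\bigvee_ip_i\Big)=0.
\end{equation}
We also use the statements obtained from these by taking adjoints. The matrix algebra $M_2(M)$ is again an \AW-algebra \cite{Ber58}.

The algebra $M$ is {\bf properly infinite} if it has no non-zero finite central projection. By the halving lemma \cite[\S17]{Ber72}, this holds if and only if there are $v,S\in M$ with
\begin{equation}\label{eq:halving}
v^*v=S^*S=1,\qquad vv^*+SS^*=1.
\end{equation}
In this case $v^*S=0$.

We reserve $\bigvee,\bigwedge$ for the operations in $\Proj(M)$, and write $\sup,\inf$ for those in the ordered space $M_\sa$ of self-adjoint elements. We say that $M$ is {\bf monotone complete} if every directed subset of $M_\sa$ with an upper bound has a supremum. In the terminology of \cite{Gig25}, $M_\sa$ is then locally directed complete.

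A map $T$ between partial orders has the $\mcp$ if, for every directed set $D$ with a supremum, $T(\sup D)$ is the supremum of $T(D)$. A {\bf chain} is a non-decreasing family $(a_\gamma)_{\gamma<\lambda}$ indexed by an ordinal $\lambda>0$. The next lemma is due to Iwamura and Markowsky, see \cite{Mar76}.

\begin{lemma}[Chains suffice]\label{le:chains}
Let $X$ be a partial order in which every chain with an upper bound has a supremum. Then every directed subset with an upper bound has a supremum. Moreover, a map $T$ from $X$ to a partial order that preserves the suprema of chains has the $\mcp$.
\end{lemma}
\begin{proof}
Chains of length two show that $T$ is monotone. We prove both claims by induction on the cardinality $\kappa$ of the directed set $D$. If $D$ is countable, it contains a cofinal non-decreasing sequence and we are done.

Otherwise write $D=\{d_\gamma:\gamma<\kappa\}$, and choose $f:D^2\to D$ assigning an upper bound to each pair. Let $D_\gamma$ be the smallest subset of $D$ that is closed under $f$ and contains $d_\beta$ for all $\beta\leq\gamma$. These sets are directed, increase with $\gamma$, cover $D$ and have cardinality less than $\kappa$. By induction $s_\gamma:=\sup D_\gamma$ exists and $T(s_\gamma)=\sup T(D_\gamma)$. The $s_\gamma$ form a chain with the same upper bounds as $D$, and the $T(s_\gamma)$ have the same upper bounds as $T(D)$. Both claims follow.
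\end{proof}

\subsection{Null projections and the Monotone Convergence Property}\label{se:null}

Property \eqref{eq:join} lets us pass equalities to joins, but says nothing about inequalities. We therefore turn an inequality into an equality by adding a coordinate of opposite sign: a form $y$ is non-negative on a subspace when that subspace carries a graph that is null for $y\oplus(-1)$. Graphs are used in this way in the theory of Krein spaces. The successor step below is the usual Cholesky factorization.

\begin{lemma}[Positivity passes to joins]\label{le:pos}
Let $M$ be an \AW-algebra, $y\in M_\sa$ and $(p_\gamma)_{\gamma<\lambda}$ a chain of projections with join $p$. If $p_\gamma yp_\gamma\geq0$ for every $\gamma$, then $pyp\geq0$.
\end{lemma}
\begin{proof}
It suffices to prove the conclusion for $y+\eps$, for every $\eps>0$. So we assume that $p_\gamma yp_\gamma\geq\eps p_\gamma$ for every $\gamma$.

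Call $z\in M$ a \emph{root on} a projection $q$ if $z=qzq$ and $z^*z=qyq$. We construct by recursion roots $z_\gamma$ on $p_\gamma$ such that $z_\gamma p_\beta=z_\beta$ for $\beta\leq\gamma$. Let $\delta\leq\lambda$, suppose that $z_\beta$ is defined for $\beta<\delta$, and put $q:=\bigvee_{\beta<\delta}p_\beta$.

\smallskip
\noindent{\sc Step 1: gluing.} We claim that there is a root $z$ on $q$ with $zp_\beta=z_\beta$ for all $\beta<\delta$. If $q=0$ we take $z=0$. Otherwise consider, in $M_2(M)$,
\[
J:=\begin{pmatrix}y&0\\0&-1\end{pmatrix},\qquad
E:=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
g_\beta:=\begin{pmatrix}p_\beta&0\\z_\beta&0\end{pmatrix},\qquad
\Gamma:=\bigvee_{\beta<\delta}\ell(g_\beta).
\]
For $\beta\leq\beta'<\delta$ we have $z_\beta^*z_{\beta'}=p_\beta z_{\beta'}^*z_{\beta'}=p_\beta yp_{\beta'}$, that is, $g_\beta^*Jg_{\beta'}=0$. By taking adjoints, the same holds for $\beta'\leq\beta$. Applying \eqref{eq:supp} and \eqref{eq:join} on both sides we get
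\begin{equation}\label{eq:null}
\Gamma J\Gamma=0.
\end{equation}
Since $J\leq(1+\|y\|)E-1$, this gives $\Gamma\leq(1+\|y\|)\Gamma E\Gamma$. Hence $\Gamma E\Gamma$ has an inverse $h$ in $\Gamma M_2(M)\Gamma$. Write
\[
k:=hE=\begin{pmatrix}k_1&0\\k_2&0\end{pmatrix}.
\]
From $g_\beta=\Gamma g_\beta$ we get $kg_\beta=h\Gamma E\Gamma g_\beta=g_\beta$, which means that
\[
k_1p_\beta=p_\beta,\qquad k_2p_\beta=z_\beta\qquad\forall\beta<\delta.
\]
By \eqref{eq:join}, the first identity gives $k_1q=q$. Moreover $k=\Gamma k$, so \eqref{eq:null} yields $k^*Jk=0$, that is, $k_1^*yk_1=k_2^*k_2$.

Put $z:=k_2q$. Then $z^*z=qyq$ and $zp_\beta=z_\beta$. Finally $(1-q)zp_\beta=0$ for all $\beta<\delta$, so $(1-q)z=0$ by \eqref{eq:join}. The claim is proved.

\smallskip
\noindent{\sc Step 2: extension.} Suppose that $\delta<\lambda$. Since $q\leq p_\delta$, we have $qyq\geq\eps q$. Let $r$ be the inverse of $qyq$ in $qMq$, with $r=0$ if $q=0$, and put
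\[
m:=ryp_\delta,\qquad \sigma:=(p_\delta-m)^*y(p_\delta-m).
\]
Then $qm=m$, $mq=q$ and $qy(p_\delta-m)=0$. It follows that
\[
p_\delta yp_\delta=m^*ym+\sigma.
\]
The element $p_\delta-m$ belongs to $p_\delta Mp_\delta$ and satisfies $(p_\delta-m)q=0$. Therefore $\sigma$ is a positive element of $(p_\delta-q)M(p_\delta-q)$.

Define $z_\delta:=zm+\sigma^{1/2}\in p_\delta Mp_\delta$. Since $z^*\sigma^{1/2}=0$, we have $z_\delta^*z_\delta=m^*ym+\sigma=p_\delta yp_\delta$. Also $z_\delta q=z$, so that $z_\delta p_\beta=z_\beta$ for $\beta<\delta$. This completes the recursion.

\smallskip
Step 1 with $\delta=\lambda$ now produces a root $z$ on $p$. Hence $pyp=z^*z\geq0$.
\end{proof}

\begin{theorem}[Compressions have the $\mcp$]\label{thm:mcp}
Let $M$ be an \AW-algebra and $x\in M$. Then for every directed family $(p_i)$ of projections we have
\[
x^*\Big(\bigvee_ip_i\Big)x=\sup_i\,x^*p_ix.
\]
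\end{theorem}
\begin{proof}
By Lemma \ref{le:chains}, applied to $\Proj(M)$, we may assume that the family is a chain. Let $p$ be its join. Clearly $x^*px$ is an upper bound of the elements $x^*p_ix$. Let $u$ be another upper bound. For $\eps>0$ the element $u_\eps:=u+\eps$ is positive and invertible. Put $y:=1-xu_\eps^{-1}x^*$. For every projection $q$ we have
\[
x^*qx\leq u_\eps\qquad\Leftrightarrow\qquad\|qxu_\eps^{-1/2}\|\leq1\qquad\Leftrightarrow\qquad qyq\geq0.
\]
These conditions hold for each $q=p_i$, hence for $q=p$ by Lemma \ref{le:pos}. Thus $x^*px\leq u+\eps$ for every $\eps>0$, and so $x^*px\leq u$.
\end{proof}

The choice $x=1$ gives normality.

\section{Future projections}

In this section $M$ is a properly infinite \AW-algebra and $v,S$ are as in \eqref{eq:halving}.

\subsection{Definition and construction}

\begin{definition}[Future projection]
A projection $Q\in M$ is a \emph{future projection} if $SQ=QSQ$ or, equivalently, if $QS^*=QS^*Q$.
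\end{definition}

The identity is a future projection. Moreover,
\begin{equation}\label{eq:meet}
\text{the meet of any family of future projections is a future projection.}
\end{equation}
Indeed, if $R=\bigwedge_iQ_i$, then $(1-Q_i)SR=(1-Q_i)SQ_iR=0$ for every $i$. Since $1-R=\bigvee_i(1-Q_i)$, the adjoint form of \eqref{eq:join} gives $(1-R)SR=0$.

The next lemma is the core of the paper. It says that the compression of a future projection can be lowered by any prescribed amount without leaving the class.

\begin{lemma}[One step]\label{le:step}
Let $Q$ be a future projection such that $t:=v^*Qv$ is invertible, and let $0\leq t'\leq t$. Then there is a future projection $Q'\leq Q$ with $v^*Q'v=t'$.
\end{lemma}
\begin{proof}
Put $w:=Qvt^{-1/2}$, so that $w^*w=1$ and $Qw=w$. Since $Q$ is a future projection and $S^*v=0$, we have
\begin{equation}\label{eq:w}
QS^nw=S^nw\quad\forall n\geq0,\qquad\qquad QS^*w=QS^*vt^{-1/2}=0.
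\end{equation}
For $n\geq1$ it follows that $w^*S^nw=(QS^*w)^*S^{n-1}w=0$. Therefore the $S^nw$, $n\geq0$, are isometries with mutually orthogonal ranges.

Define
\[
b:=1-t^{-1/2}t't^{-1/2},\qquad c:=(1-b)^{1/2},\qquad Z:=\sum_{n\geq0}S^nw\,c^nb.
\]
Here $0\leq b\leq1$. The series converges in norm because, by orthogonality,
\[
\Big\|\sum_{n=N}^{N'}S^nw\,c^nb\Big\|^2=\Big\|\sum_{n=N}^{N'}(1-b)^nb^2\Big\|\leq\max_{0\leq s\leq1}s(1-s)^N\leq\frac1{N+1}.
\]
We have $\sum_{n\geq0}(1-s)^ns^2=s$ on $[0,1]$. Using this, orthogonality and \eqref{eq:w}, we obtain
\begin{equation}\label{eq:Z}
Z^*Z=b,\qquad Z^*w=b,\qquad QZ=Z,\qquad QS^*Z=Zc.
\end{equation}
Let $G:=\ell(Z)$. By the third identity in \eqref{eq:Z} we have $G\leq Q$, so $Q':=Q-G$ is a projection.

We first compute its compression. The first two identities in \eqref{eq:Z} give $Z^*(w-Z)=0$. Hence $G(w-Z)=0$, that is, $Gw=Z$. Therefore
\[
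v^*Gv=t^{1/2}w^*Gw\,t^{1/2}=t^{1/2}b\,t^{1/2}=t-t',
\]
and $v^*Q'v=t'$.

It remains to see that $Q'$ is a future projection. The last identity in \eqref{eq:Z} gives $Q'S^*Z=Q'Zc=0$. Thus $Q'S^*G=0$ by \eqref{eq:supp}, that is, $GSQ'=0$. On the other hand $SQ'=QSQ'$, because $Q'\leq Q$ and $Q$ is a future projection. Subtracting, we get $SQ'=Q'SQ'$.
\end{proof}

\subsection{Lifting of chains and completeness}

\begin{theorem}[Lifting of chains]\label{thm:lift}
Let $(a_\gamma)_{\gamma<\lambda}$ be a chain in $M_\sa$ with $0\leq a_\gamma\leq\frac12$. Then there is a chain of projections $(P_\gamma)_{\gamma<\lambda}$ in $M$ such that
\[
v^*P_\gamma v=a_\gamma\qquad\forall\gamma<\lambda.
\]
\end{theorem}
\begin{proof}
We construct by recursion a non-increasing family of future projections $Q_\gamma$ with $v^*Q_\gamma v=1-a_\gamma$. The conclusion then holds with $P_\gamma:=1-Q_\gamma$.

Suppose that $Q_\beta$ is defined for $\beta<\gamma$. Put $R:=\bigwedge_{\beta<\gamma}Q_\beta$, with $R=1$ if $\gamma=0$. By \eqref{eq:meet}, $R$ is a future projection. If $\gamma>0$, Theorem \ref{thm:mcp} gives
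\[
v^*(1-R)v=\sup_{\beta<\gamma}v^*(1-Q_\beta)v=\sup_{\beta<\gamma}a_\beta\leq a_\gamma.
\]
Thus in all cases $v^*Rv\geq1-a_\gamma\geq\frac12$. Lemma \ref{le:step}, applied with $Q:=R$ and $t':=1-a_\gamma$, provides a future projection $Q_\gamma\leq R$ with the required compression.
\end{proof}

\begin{theorem}[Monotone completeness]\label{thm:main}
Every properly infinite \AW-algebra is monotone complete.
\end{theorem}
\begin{proof}
By Lemma \ref{le:chains} it suffices to consider a chain $(a_\gamma)$ with an upper bound. After subtracting $a_0$ and multiplying by a positive constant, we may assume that $0\leq a_\gamma\leq\frac12$. Let $(P_\gamma)$ be given by Theorem \ref{thm:lift}. By Theorem \ref{thm:mcp}, the element $v^*\big(\bigvee_\gamma P_\gamma\big)v$ is the supremum of the chain.
\end{proof}

\subsection{Some comments}

\begin{remark}[The Hardy space model]
Lifting positive operators to projections goes back to Naimark, and its use for \AW-algebras is the idea of \cite{CP84}. The new ingredient is the invariance under $S$, whose model is classical.

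Let $S$ be the shift on a vector-valued Hardy space and let $v$ be the inclusion of the constants. By the Beurling--Lax--Halmos theorem \cite{Hal61}, future projections correspond to inner functions $\Theta$, and $v^*Qv=\Theta(0)\Theta(0)^*$. Lemma \ref{le:step} corresponds to multiplying $\Theta$ by a factor of Blaschke--Potapov type \cite{Pot55}. Working with the projections rather than with the functions avoids any discussion of infinite products.
\end{remark}

\begin{remark}[Lifting forces proper infiniteness]\label{re:finite}
Suppose that in a unital $C^*$-algebra there are an element $x$ and projections $P_0\leq P_1\leq P_2$ with $x^*P_jx=j/4$. Then $2(P_1-P_0)x$ and $2(P_2-P_1)x$ are isometries with orthogonal ranges. So no statement like Theorem \ref{thm:lift} can hold in a non-zero finite algebra.
\end{remark}

\section{Further results}

\subsection{Completely additive maps}

Let $M$ be an \AW-algebra and $N$ a $C^*$-algebra. A positive linear map $\varphi:M\to N$ is {\bf completely additive} if, for every orthogonal family $(d_i)$ of projections, $\varphi(\bigvee_id_i)$ is the supremum in $N_\sa$ of the finite sums of the $\varphi(d_i)$.

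\begin{theorem}[Automatic $\mcp$]\label{thm:add}
Let $M$ be a properly infinite \AW-algebra, $N$ a $C^*$-algebra and $\varphi:M\to N$ positive, linear and completely additive. Then $\varphi:M_\sa\to N_\sa$ has the $\mcp$.
\end{theorem}
\begin{proof}
We write $x_\gamma\downarrow0$ if $(x_\gamma)_{\gamma<\lambda}$ is non-increasing with infimum $0$, and begin with two observations.

First, in any ordered vector space,
\begin{equation}\label{eq:sum}
x_\gamma\downarrow0\quad\text{and}\quad y_\gamma\downarrow0\qquad\Rightarrow\qquad x_\gamma+y_\gamma\downarrow0.
\end{equation}
Indeed, a lower bound $h$ of the sums satisfies $h\leq x_\gamma+y_\beta$ for all $\beta,\gamma$. Hence $h\leq y_\beta$ for all $\beta$, and so $h\leq0$.

Second, if $(R_\gamma)$ is a non-increasing family of projections of $M$, then
\begin{equation}\label{eq:proj}
\bigwedge_\gamma R_\gamma=0\qquad\Rightarrow\qquad\varphi(R_\gamma)\downarrow0.
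\end{equation}
To see this, consider the projections $d_\gamma:=(1-R_\gamma)-\bigvee_{\beta<\gamma}(1-R_\beta)$. They are orthogonal and have join $1$, and each of their finite sums lies below some $1-R_\gamma$. Complete additivity then gives $\sup_\gamma\varphi(1-R_\gamma)=\varphi(1)$, which is \eqref{eq:proj}.

By Theorem \ref{thm:main} and Lemma \ref{le:chains}, it suffices to consider a chain $(a_\gamma)$ with $0\leq a_\gamma\leq\frac12$ and supremum $a$. Put $t_\gamma:=a-a_\gamma$. We must prove that $\varphi(t_\gamma)\downarrow0$.

Let $v,S$ be as in \eqref{eq:halving}, and put $e:=vv^*$, $f:=SS^*$ and $U:=e-f$. Then $U$ is a self-adjoint unitary and
\begin{equation}\label{eq:pinch}
x+UxU=2(exe+fxf)\qquad\forall x\in M.
\end{equation}
Since $t_\gamma\downarrow0$ and $Ut_\gamma U\downarrow0$, it follows from \eqref{eq:sum} and \eqref{eq:pinch} that $et_\gamma e\downarrow0$. The map $x\mapsto vxv^*$ is an isomorphism of $M$ onto $eMe$, so $v^*t_\gamma v\downarrow0$. In other words, $\sup_\gamma v^*a_\gamma v=v^*av$.

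Now apply Theorem \ref{thm:lift} to the chain $(v^*a_\gamma v)$, obtaining projections $P_\gamma$ with join $P$. By Theorem \ref{thm:mcp} we have $v^*Pv=v^*av$. The projections $R_\gamma:=P-P_\gamma$ are non-increasing, have meet $0$ and satisfy $eR_\gamma e=et_\gamma e$. Exchanging the roles of $v$ and $S$, we find in the same way non-increasing projections $R'_\gamma$ with meet $0$ and $fR'_\gamma f=ft_\gamma f$. By \eqref{eq:pinch},
\[
0\leq t_\gamma\leq2eR_\gamma e+2fR'_\gamma f\leq R_\gamma+UR_\gamma U+R'_\gamma+UR'_\gamma U.
\]
Property \eqref{eq:proj} applies to each of the four families on the right. By \eqref{eq:sum} we conclude that $\varphi(t_\gamma)\downarrow0$.
\end{proof}

An {\bf \AW-subalgebra} of an \AW-algebra $N$ is a $C^*$-subalgebra that is itself an \AW-algebra and in which joins of projections agree with those of $N$.

\begin{corollary}[Monotone closedness]\label{cor:closed}
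Let $M,N$ be \AW-algebras, with $M$ properly infinite. Every $*$-homomorphism $\pi:M\to N$ that preserves joins of orthogonal projections has the $\mcp$.

In particular, if $M$ is an \AW-subalgebra of $N$, then every norm bounded directed subset of $M_\sa$ has a supremum in $N_\sa$, and this supremum belongs to $M$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:mcp}, applied in $N$ with $x=1$, the join of an orthogonal family of projections of $N$ is the supremum of its finite sums. So $\pi$ is completely additive and Theorem \ref{thm:add} applies. For the last claim, take for $\pi$ the inclusion and use Theorem \ref{thm:main}.
\end{proof}

\subsection{Countability, corners and types}

The lifting theorem also bounds the size of the directed sets that one needs to consider. For $\kappa=\aleph_0$, the next statement says that $M_\sa$ is first countable in the sense of \cite{Gig25}.

\begin{corollary}
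Let $\kappa$ be an infinite cardinal. Let $M$ be a properly infinite \AW-algebra in which every orthogonal family of non-zero projections has cardinality at most $\kappa$. Then every directed set $D\subset M_\sa$ with an upper bound has a directed subset of cardinality at most $\kappa$ with the same supremum.
\end{corollary}
\begin{proof}
Suppose not. We choose recursively increasing directed sets $D_\gamma\subset D$, $\gamma<\kappa^+$, of cardinality at most $\kappa$, starting from a singleton. Given the earlier ones, their union $D'$ is directed and has cardinality at most $\kappa$. Hence some $d\in D$ does not lie below $\sup D'$. We let $D_\gamma$ be a directed subset of $D$ of cardinality at most $\kappa$ that contains $D'$ and $d$.

The elements $\sup D_\gamma$ form a strictly increasing bounded chain. After normalization, Theorem \ref{thm:lift} lifts it to a strictly increasing chain of projections $(P_\gamma)$. The differences $P_{\gamma+1}-P_\gamma$ are then $\kappa^+$ non-zero orthogonal projections, a contradiction.
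\end{proof}

For the last statement we need two published results. Type I \AW-algebras are monotone complete, see \cite{SW15}. Also, by \cite{Ham82}, for every monotone complete $C^*$-algebra $M$ there is a monotone complete $C^*$-algebra $M\overline\otimes B(\ell^2)$ that contains $B(\ell^2)$ as a unital subalgebra and whose corner by a rank one projection of $B(\ell^2)$ is isomorphic to $M$.

\begin{corollary}\label{cor:types}
Let $M$ be an \AW-algebra. Then:
\begin{itemize}
\item[i)] If $M$ has no direct summand of type ${\rm II}_1$, it is monotone complete.
\item[ii)] $M$ is monotone complete if and only if it is isomorphic to $eNe$, for some properly infinite \AW-algebra $N$ and some projection $e\in N$.
\end{itemize}
\end{corollary}
\begin{proof}
In case (i), $M$ is the direct sum of a type I algebra and a properly infinite one, and both are monotone complete.

For the `only if' in (ii), take $N:=M\overline\otimes B(\ell^2)$. It is an \AW-algebra because it is monotone complete, and it satisfies \eqref{eq:halving} because $B(\ell^2)$ does. For the `if', it suffices to consider a directed set $D\subset eNe$ with $0\leq d\leq e$ for all $d\in D$. By Theorem \ref{thm:main} it has a supremum $a$ in $N_\sa$. Since $0\leq a\leq e$, we have $a\in eNe$, and so $a$ is also the supremum of $D$ in $eNe$.
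\end{proof}

\end{document}
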